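# The stationary self-repelling Brownian polymer converges to the true self-repelling motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional Brownian polymer of Durrett and Rogers with a smooth, compactly supported, positive definite interaction of positive integral, started from its stationary environment. We prove that under the scaling $t^{2/3}$ it converges, together with its local time profile, to the true self-repelling motion of Tóth and Werner. All moments converge, so $\mathbb E X_t^2\sim Ct^{4/3}$. For these interactions this proves the variance conjecture of Tarrès, Tóth and Valkó and the stationary form of the Tóth–Werner conjecture. The best previous bounds on the variance were $t^{5/4}$ and $t^{3/2}$.

## 1. Introduction

### 1.1 The problem and previous results

The Brownian polymer of Durrett and Rogers [5] is the process
$$
dX_t=dB_t+\omega_t(X_t)\,dt,\qquad \omega_t(x)=\omega(x)+\int_0^tF(x-X_s)\,ds,\qquad X_0=0. \tag{1}
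$$
They took $\omega\equiv0$. It is a continuous version of the true self-avoiding walk of Amit, Parisi and Peliti [1].

Mountford and Tarrès [12] found the growth rate of $X_t$ for a long-range repulsive force $F$. They also recorded the main open problem, due to Tóth and Werner [16]: for short-range repulsion, $X_t/t^{2/3}$ should converge in law. The expected limit is the true self-repelling motion (TSRM).

We work in the stationary setting of Tarrès, Tóth and Valkó [14]. Throughout,
$$
F=-b',\qquad b\in C_c^\infty(\mathbb R)\text{ is even},\qquad \hat b\ge0,\qquad \sigma^2:=\int b>0. \tag{A}
$$
An example is the convolution of an even bump function with itself. The initial field $\omega$ is independent of $B$. Its law $\pi$ is centred Gaussian with covariance $b(x-y)$.

It was proved in [14] that
$$
t^{5/4}\lesssim \mathbb E X_t^2\lesssim t^{3/2},
$$
where the lower bound holds in the sense of Laplace transforms. The order $t^{4/3}$ was conjectured there (Conjecture 2, case $\alpha=0$). Giles and Gräfner [6] extended the same bounds to singular interactions. To my knowledge neither exponent has been improved. Gaussian limits are known in dimension at least three [7], and in dimension two at weak coupling [2].

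The exponent $2/3$ and convergence to the TSRM are known for certain lattice walks, by work of Tóth [15], Newman and Ravishankar [13], Kosygina and Peterson [11], and Kosygina, Marêché, Mountford and Peterson [10]. Those proofs rest on an exact Markov property of local times in the space variable. As noted in [6], a smooth interaction destroys this property.

### 1.2 Results

Define the potential
$$
H_t(x)=-\int_0^x\omega(y)\,dy+\int_0^t b(x-X_s)\,ds,
$$
so that $\omega_t=-H_t'$. Rescale by
$$
X^N_t=\frac1N X_{N^{3/2}t/\sigma},\qquad H^N_t(x)=\frac1{\sigma\sqrt N}H_{N^{3/2}t/\sigma}(Nx).
$$
Let $\mathfrak X$ be the stationary TSRM and $\mathfrak H_t$ its profile at time $t$ (see §1.3).

**Theorem 1.** *Assume (A). As $N\to\infty$, $(X^N,H^N)$ converges in law to $(\mathfrak X,\mathfrak H)$, for the topology of locally uniform convergence. The same holds if the law of $\omega$ is only absolutely continuous with respect to $\pi$.*

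**Theorem 2.** *Assume (A) and $\omega\sim\pi$. For every $p>0$,*
$$
\lim_{t\to\infty}\frac{\mathbb E|X_t|^p}{(\sigma t)^{2p/3}}=\mathbb E|\mathfrak X_1|^p\in(0,\infty).
$$
*In particular, $\mathbb E X_t^2\sim(\int b)^{2/3}\,\mathbb E[\mathfrak X_1^2]\;t^{4/3}$.*

No smallness assumption is made, and the limit depends on $b$ only through $\int b$. The law of $\mathfrak X_1$ is explicit and non-Gaussian [3, 4]. The theorems do not cover the initial condition $\omega\equiv0$ or interactions of unbounded range.

### 1.3 The limit process

Call a pair of continuous processes $(\mathsf X_t,\mathsf H_t(x))$, $t\ge0$, $x\in\mathbb R$, **admissible** if the following hold.

1. $\mathsf X_0=0$, and $\mathsf L_t:=\mathsf H_t-\mathsf H_0$ is the occupation density of $\mathsf X$ on $[0,t]$.
2. $\mathsf H_0$ is a two-sided standard Brownian motion.
3. The law of $\Theta_t:=(\mathsf X_{t+\cdot}-\mathsf X_t,\ \mathsf H_{t+\cdot}(\mathsf X_t+\cdot)-\mathsf H_t(\mathsf X_t))$ does not depend on $t$.
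4. $\mathsf X_t/t\to0$ in probability.

For such a pair, $h\ge0$ and $y\ge z$, put
$$
\mathsf t^z_h=\inf\{t:\mathsf L_t(z)>h\},\qquad \phi_{z,y}(h)=\mathsf L_{\mathsf t^z_h}(y),\qquad \Lambda_{z,h}(y)=\mathsf H_0(y)+\phi_{z,y}(h).
$$
We call the $\Lambda_{z,h}$ with $z\ge0$ the **forward lines**.

The stationary TSRM is built from the Brownian web in the whole plane, with standard Brownian lines. The line through the origin is $\mathfrak H_0$. A curve traces the contour of the web above $\mathfrak H_0$, filling unit area per unit time. Its first coordinate is $\mathfrak X_t$, and $\mathfrak H_t$ is the upper boundary of the filled region. We use the following facts from [16]; see also [3, §2].

**(T)** *The pair $(\mathfrak X,\mathfrak H)$ is admissible. Its forward lines are coalescing Brownian motions started from the points $(z,\mathfrak H_0(z)+h)$, and $\Lambda_{0,0}=\mathfrak H_0$ on $[0,\infty)$.*

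### 1.4 Method

The proof rests on one identity (Lemma 3). If a function is harmonic for the polymer to the right of the origin, then its flux at $y+1$ has zero conditional expectation given the environment to the left of $y$. We draw two consequences.

* **Locality (§4).** What the polymer does in one region hardly depends on the environment or the noise in another. This replaces the missing spatial Markov property.
* **Screening (§5).** Once the polymer has crossed a region, the later slope there can remain correlated with the initial slope only at a definite cost in Dirichlet energy.

Together they give the sharp moment bound (§6). They also force the forward lines of any subsequential limit to be coalescing Brownian motions, which identifies the limit (§§7–8).

The invariant measure and the Fock space formalism come from [14]. The chaos truncation in Lemma 2 is a standard device [9]. The idea of recovering a process from the joint law of its local time profiles comes from [16, 11, 10].

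## 2. Preliminaries

Replacing $(X_t,\omega(x),b(x))$ by $(r^{-1}X_{r^2t},r\omega(rx),r^2b(rx))$ does not affect the theorems. We therefore assume $b=0$ outside $(-1,1)$. Under $\pi$, the restrictions of $\omega$ to sets at distance at least 1 are then independent.

The model is invariant under translations and under $(X,\omega(x))\mapsto(-X,-\omega(-x))$. Every statement below thus has translated and mirror versions. The letters $C,c$ denote positive constants, which may depend on $b$.

We take three facts from [14, §1.3, Theorem 1 and Corollary 1]:

* Equation (1) has a pathwise unique strong solution.
* The measure $\pi$ is invariant and ergodic for the Markov process $\eta_t=\omega_t(X_t+\cdot)$.
* $X_t/t\to0$ almost surely.

Allowing arbitrary starting points, $Z_t=(X_t,\omega_t)$ is therefore a strong Markov process with invariant measure $\mu=dx\otimes\pi$. We write $(\mathcal F_t)$ for its filtration and $T_y$ for the hitting time of $y$ by $X$. Stationarity of the drift gives
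$$
\|X_t-X_0\|_{L^p}\le C_p(\sqrt t+t). \tag{2}
$$

For $m\ge1$ let $V=m^{-1}1_{[-m,0]}$. Under $\mathbb P_V$, the point $X_0$ has density $V$ and is independent of $\omega\sim\pi$. Put
$$
A_t=\int_0^tV(X_u)\,du,\qquad \tau_s=\inf\{t:A_t>s\}.
$$

**Lemma 1.**

*(a) For measurable $\kappa,\Psi\ge0$,*
$$
\mathbb E_V\int_0^\infty\kappa(A_t)\Psi(Z_t)\,dt\le\int_0^\infty\kappa(s)\,ds\int\Psi\,d\mu .
$$

*(b) Under $\mathbb P_V$, $A_\infty=\infty$ almost surely and $(Z_{\tau_s})_{s\ge0}$ is a stationary Markov process.*

*(c) For $\ell\ge m$ and $\psi=m^{-1}1_{[\ell,\ell+m]}$,*
$$
\mathbb E_V\Big|\int_0^{\tau_s}\psi(X_t)\,dt-s\Big|\le C\Big(\sqrt\ell+\frac sm\Big).
$$
*In particular, $\mathbb P_V(T_\ell>\tau_s)\le C(\sqrt\ell/s+1/m)$.*

*Proof.* (a) By invariance of $\mu$, the contribution of $t\in[0,T]$ equals
$$
\mathbb E_\mu\Big[\Psi(Z_T)\int_0^TV(X_u)\,\kappa(A_T-A_u)\,du\Big].
$$
The inner integral is at most $\int\kappa$.

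(b) Take $\kappa=1_{[0,s]}$ and $\Psi=1_{\{|x|\le\delta T\}}$ in (a), divide by $T$ and let $T\to\infty$. Since $X_t/t\to0$, we get $\mathbb P_V(A_\infty\le s)\le2s\delta$ for every $\delta>0$. Hence $A_\infty=\infty$.

Next let $0\le\Psi\le1$ be continuous. Applying (a) to $V\Psi$ gives $\mathbb E_V\Psi(Z_{\tau_s})\le\int V\Psi\,d\mu$ for almost every $s$, and then for all $s$ by right-continuity. The same bound for $1-\Psi$ gives equality.

(c) Let $\chi(y)=\int_{-\infty}^y(V-\psi)$. Then
$$
\int\chi\,(\omega_{\tau_s}-\omega)=\int_0^{\tau_s}\big(b*(V-\psi)\big)(X_t)\,dt .
$$
By (b), the left side has $L^1$ norm at most $C\sqrt\ell$. Moreover $\|b*(V-\psi)-\sigma^2(V-\psi)\|_{L^1(\mathbb R)}\le C/m$. By (a), replacing $b*(V-\psi)$ by $\sigma^2(V-\psi)$ costs at most $Cs/m$ in $L^1$. ∎

## 3. The flux identity

Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\pi)$. We regard $f(x,\omega)$ as a function $x\mapsto f(x)\in L^2(\pi)$, and a prime denotes $\partial_x$. Let $\Pi_y$ be conditional expectation given $\omega|_{(-\infty,y]}$.

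Let $\mathcal N$ be the number operator, which equals $k$ on the $k$th Wiener chaos. For $\xi$ in the first chaos, let $a(\xi)$ be the derivative in the direction $\mathrm{Cov}(\xi,\omega(\cdot))$, and let $a^*(\xi)$ be its adjoint. The following facts are standard [8]:

* $a(\xi)+a^*(\xi)$ is multiplication by $\xi$.
* Both $\|a(\xi)g\|$ and $\|a^*(\xi)g\|$ are at most $\|\xi\|\,\|(1+\mathcal N)^{1/2}g\|$.
* $a(\xi)\mathcal N=(\mathcal N+1)a(\xi)$ and $a(\xi)\Pi_y=\Pi_ya(\Pi_y\xi)$.

Thus $\Pi_y$ commutes with $a(\xi)$ and $a^*(\xi)$ if $\Pi_y\xi=\xi$. If instead $\Pi_y\xi=0$, then
$$
\Pi_ya^*(\xi)=0,\qquad \Pi_ya(\xi)g=\Pi_y[\xi g],\qquad \|\Pi_y[\xi g]\|\le\|\xi\|\,\|g\|. \tag{3}
$$
The last bound is the conditional Cauchy–Schwarz inequality.

Put $a_x=a(\omega(x))$. The generator of $Z$ is
$$
\mathcal Lf=\tfrac12f''+\omega(x)f'+a(\omega'(x))f=J'+a_x^*f',\qquad J:=\tfrac12f'+a_xf. \tag{4}
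$$
We call $J$ the **flux** of $f$.

A *weight* is a bounded, compactly supported function $V\ge0$ with $\int V>0$. Put $\langle f,g\rangle_V=\int V\langle f,g\rangle\,dx$. For $\varepsilon>0$ and $G$ with $\|(1+\mathcal N)^{1/2}G\|_V<\infty$, define
$$
K_V^\varepsilon G(z)=\mathbb E_z\int_0^\infty V(X_t)G(Z_t)\exp\Big(-\varepsilon t-\int_0^tV(X_u)\,du\Big)dt .
$$

**Lemma 2.** *Let $f=K_V^\varepsilon G$. Then $f\in H^2(\mathbb R;L^2(\pi))$, $\mathcal N^{1/2}f\in H^1(\mathbb R;L^2(\pi))$ and $(V+\varepsilon-\mathcal L)f=VG$. Under $\mathbb P_\mu$,*
$$
df(Z_t)=\mathcal Lf(Z_t)\,dt+f'(Z_t)\,dB_t. \tag{5}
$$
*Moreover,*
$$
\int\Big((V+\varepsilon)\|f\|^2+\tfrac12\|f'\|^2\Big)dx=\langle f,G\rangle_V\le\|G\|_V^2. \tag{6}
$$

*Proof.* Consider $H^1$ functions with values in the chaoses of order at most $k$. On this space the form
$$
\int\Big((V+\varepsilon)\langle g,f\rangle+\tfrac12\langle g',f'\rangle+\langle g',a_xf\rangle-\langle a_xg,f'\rangle\Big)dx
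$$
is bounded. It is coercive, since the last two terms cancel when $g=f$. By Lax–Milgram there is $f_k$ for which it equals $\langle g,G\rangle_V$ for all $g$. Taking $g=f_k$ bounds $f_k$ in $H^1$.

For $g=\mathcal Nf_k$, the last two terms add up to $-\langle a_xf_k,f_k'\rangle$, whose absolute value is at most $C\|\mathcal N^{1/2}f_k\|\|f_k'\|$. Since $\varepsilon>0$, it follows that $\mathcal N^{1/2}f_k$ is bounded in $H^1$ uniformly in $k$. A weak limit $\tilde f$ solves the equation, which then gives $\tilde f''\in L^2$.

Consider finite sums of products of a function in $C_c^\infty(\mathbb R)$ and a polynomial in finitely many values of $\omega$. They are dense for the norm $\|f\|_{H^2}+\|\mathcal N^{1/2}f\|_{H^1}$, and this norm controls $\|\mathcal Lf\|_{L^2(\mu)}$. Itô's formula (5) holds for them, and extends to $\tilde f$ by invariance of $\mu$. The usual Feynman–Kac martingale now shows that $\tilde f=f$. Pairing the equation with $f$ gives (6). ∎

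We shall also use the elementary inequality
$$
\|w(x)\|^2\le\frac{2}{\int_IV}\int_IV\|w\|^2+2|I|\int_I\|w'\|^2, \tag{7}
$$
valid for $x$ in an interval $I$ and $w\in H^1(I;L^2(\pi))$.

**Lemma 3 (zero conditional flux).** *Let $V$ be a weight supported in $(-\infty,0]$, and let $J$ be the flux of $f=K_V^\varepsilon G$. Then*
$$
\|\Pi_yJ(y+1)\|\to0\qquad(\varepsilon\to0),
$$
*uniformly over $\|G\|_V\le1$ and locally uniformly in $y\ge0$.*

*Proof.* For $x\ge y+1$ we have $\Pi_y\omega(x)=0$ and $\mathcal Lf=\varepsilon f$. So (3) and (4) give
$$
(\Pi_yJ)'=\varepsilon\Pi_yf,\qquad \Pi_yJ=\tfrac12\Pi_yf'+\Pi_y[\omega(x)f].
$$
For $\ell\ge2$ let $\psi(x)=((x-y)\log\ell)^{-1}1_{[y+1,y+\ell]}(x)$, a probability density. By the first identity and (6), $\Pi_yJ(y+1)$ is within $\sqrt{\varepsilon\ell}$ of $\int\psi\,\Pi_yJ$.

Put $\Omega(x)=\int_x^\infty\psi\omega$, so that $\|\Omega(x)\|^2\le C(x-y)^{-1}(\log\ell)^{-2}$ for $x\ge y+1$. Integration by parts gives
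$$
\int\psi\,\omega f=\Omega(y+1)f(y+1)+\int_{y+1}^{y+\ell}\Omega f' .
$$
Using (3), (6) and Cauchy–Schwarz, we obtain
$$
\|\Pi_yJ(y+1)\|\le\sqrt{\varepsilon\ell}+\frac{C(1+\|f(y+1)\|)}{\sqrt{\log\ell}} .
$$
By (6) and (7), $\|f(y+1)\|$ is bounded uniformly in $\varepsilon$ and $G$, and locally uniformly in $y$. Take $\ell=\varepsilon^{-1/2}$. ∎

## 4. Locality

**Proposition 4.** *Let $N\ge1$, and let $V$ be a weight supported in $(-\infty,0]$ with $\int_{-N}^0V\ge1/N$. The following holds for all sufficiently small $\varepsilon$, depending on $V$ and $N$. If $\Pi_0G=G$, $\|G\|_V\le1$ and $0\le d\le N$, then $f=K_V^\varepsilon G$ satisfies*
$$
\int_d^\infty\|f'\|^2+\sup_{|x|\le N}\|f(x)-\Pi_df(x\wedge d)\|^2\le CN e^{-cd/\sqrt N}.
$$
*The constants depend only on $b$.*

*Proof.* For $y\ge0$ put $u_y=(1-\Pi_y)f$ and
$$
\mathcal E(y)=\int_{-\infty}^y\Big((V+\varepsilon)\|u_y\|^2+\tfrac12\|u_y'\|^2\Big)+\int_y^\infty\Big(\varepsilon\|f\|^2+\tfrac12\|f'\|^2\Big).
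$$
This is nonincreasing in $y$, and at most 1 by (6). For $y\le N$, (7) gives
$$
\sup_{-N\le x\le y}\|u_y(x)\|^2\le10N\mathcal E(y). \tag{8}
$$
Also $\|f(x)-f(d)\|^2\le2N\mathcal E(d)$ for $d\le x\le N$. It therefore suffices to show that $\mathcal E(d)\le Ce^{-cd/\sqrt N}$.

We have $J'=(V+\varepsilon)f-VG-a_x^*f'$. On $x>y$, the integrand of $\mathcal E(y)$ is thus $\langle f,J\rangle'$. On $x<y$ it is $\langle u_y,J\rangle'$, because $\Pi_y$ commutes with $a_x$ there and $(1-\Pi_y)G=0$. Since $f,J\in H^1$, there are no boundary terms at infinity. Hence
$$
\mathcal E(y)=-q(y),\qquad\text{where } q(x):=\langle\Pi_yf(x),J(x)\rangle .
$$

By Lemma 3, $q(y+1)=o(1)$ as $\varepsilon\to0$, uniformly in $G$ and $y\le N$. For $y\le x\le y+1$,
$$
q'=\tfrac12\|\Pi_yf'\|^2+\varepsilon\|\Pi_yf\|^2+\langle f',(\Pi_ya_x-a_x\Pi_y)f\rangle .
$$
Let $\xi=(1-\Pi_y)\omega(x)$ and $\Delta_y=\Pi_{y+1}-\Pi_y$. Since $\Pi_y\xi=0$ and $\Pi_{y+1}\xi=\xi$,
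$$
(\Pi_ya_x-a_x\Pi_y)f=\Pi_y[\xi f]=\Pi_y[\xi\,\Delta_yf].
$$
By (3) this has norm at most $C\|\Delta_yf\|$. Consequently
$$
\mathcal E(y)\le\int_y^{y+1}\Big(\tfrac12\|f'\|^2+\varepsilon\|f\|^2+C\|f'\|\,\|\Delta_yf\|\Big)+o(1). \tag{9}
$$

Let $\ell$ be a positive integer and $0\le z\le N-\ell$. We sum (9) over $y=z,z+1,\dots,z+\ell-1$. These $\Delta_y$ are mutually orthogonal projections. Writing $f(x)=f(z)+\int_z^xf'$ and using (8),
$$
\sum_y\int_y^{y+1}\|\Delta_yf\|^2\le2\|u_z(z)\|^2+2\ell\int_z^{z+\ell}\|f'\|^2\le CN\mathcal E(z).
$$
Cauchy–Schwarz now gives
$$
\ell\,\mathcal E(z+\ell)\le C_1\sqrt N\,\mathcal E(z)+o(1).
$$
Take $\ell=\lceil2C_1\sqrt N\rceil$ and iterate. This gives $\mathcal E(d)\le2^{-\lfloor d/\ell\rfloor}+o(1)$, as required. ∎

## 5. Screening

In this section $V=m^{-1}1_{[-m,0]}$, as in Lemma 1. Let $P_h$ be the transition semigroup of $(Z_{\tau_h})$. By stationarity and right-continuity, it is a strongly continuous contraction semigroup for $\|\cdot\|_V$. For $n\ge6$ put
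$$
G(\omega)=\int_0^n\omega(y)\,dy,\qquad G_h=G(\omega_{\tau_h}),\qquad v(h)=\frac1n\|P_hG\|_V^2 .
$$
The function $v$ is nonincreasing and bounded by $C$.

**Proposition 5.** *For each $\gamma>0$ there is $C_\gamma$ such that, for all $m\ge1$, $n\ge C_\gamma$ and $0<s<h$,*
$$
\mathbb P_V(A_{T_n}<s)\le\gamma+C_\gamma\sqrt{v(h-s)-v(h)}+C(h/\sqrt n)^{1/3}, \tag{10}
$$
$$
\tfrac1n|\mathbb E_V[G_hG_0]|\le\gamma+C_\gamma\sqrt{v(h-s)-v(h)}+C\sqrt{\mathbb P_V(A_{T_n}\ge s)} . \tag{11}
$$

*Proof.* We drop the subscript $V$ from $\mathbb P$ and $\mathbb E$.

**Step 1: a discrete clock.** Let $s_1<s_2<\cdots$ be an independent Poisson process of rate $\theta$. Put $\zeta_0=0$ and $\zeta_j=\tau_{s_j}$. Let $j(t)$ be the index with $\zeta_{j(t)}\le t<\zeta_{j(t)+1}$, and add this counting process to the filtration. Set
$$
k=\lceil\theta h\rceil,\qquad l=\lfloor\theta s\rfloor,\qquad f_k=G,\qquad f_j=K^\varepsilon_{\theta V}f_{j+1}\quad(0\le j<k).
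$$
On $\{t<\zeta_k\}$, the Markov property gives
$$
\mathbb E\big[e^{-\varepsilon\zeta_k}G(\omega_{\zeta_k})\mid\mathcal F_t\big]=e^{-\varepsilon t}f_{j(t)}(Z_t). \tag{12}
$$
By (6),
$$
\int\|f_j'\|^2\le2\theta\langle f_j,f_{j+1}-f_j\rangle_V\le\theta\big(\|f_{j+1}\|_V^2-\|f_j\|_V^2\big). \tag{13}
$$

**Step 2: the part of $G_0$ that the polymer reaches.** Fix $\delta>0$. For $5\le y\le n-1$, let $O_y(t)$ be the time spent in $I_y=[y-4,y-1]$ up to time $t$. Define
$$
r_y(t)=\delta^{-1}1\{X_t\in I_y,\ O_y(t)\le\delta,\ t<T_{y-1}\wedge\zeta_l\},
$$
$$
\alpha_y=\int_0^\infty r_y(t)\,dt\in[0,1],\qquad S=\int_5^{n-1}\alpha_y\,\omega(y)\,dy .
$$

Suppose $T_n\le\zeta_l$ but $\alpha_y<1$. Then $O_y(T_{y-1})<\delta$. Up to time $T_{y-1}$, the drift on $[y-3,y-1]$ is therefore bounded by $\sup_{I_y}|\omega|+\delta\|b'\|_\infty$. Yet after $T_{y-2}$ the polymer leaves this interval within time $\delta$. Hence
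$$
1\le\sup_{u\le\delta}|B_{T_{y-2}+u}-B_{T_{y-2}}|+\delta\sup_{I_y}|\omega|+\delta^2\|b'\|_\infty .
$$
This has probability at most some $p(\delta)$, which depends only on $b$ and $\delta$ and tends to 0 with $\delta$.

Let $\mathcal A_y$ be generated by $X_0$, $B$, the $s_j$ and $\omega|_{(-\infty,y-1]}$. The path up to $T_{y-1}$ is $\mathcal A_y$-measurable, and so is $\alpha_y$. The variable $\omega(y)$ is independent of $\mathcal A_y$. Thus $\alpha_y\omega(y)$ and $\alpha_{y'}\omega(y')$ are orthogonal when $|y-y'|\ge1$, and the same holds with $1-\alpha$ in place of $\alpha$. Therefore
$$
\mathbb ES^2\le Cn,\qquad \mathbb E(G_0-S)^2\le C+Cn\big(\mathbb P(T_n>\zeta_l)+p(\delta)\big). \tag{14}
$$
Since $\mathrm{Cov}(G_0,\omega(y))=\sigma^2$, Gaussian regression on $\omega(y)$ also gives
$$
\mathbb E[G_0S]=\sigma^2\int_5^{n-1}\mathbb E\alpha_y\,dy\ge\sigma^2(n-6)\big(\mathbb P(T_n\le\zeta_l)-p(\delta)\big). \tag{15}
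$$

**Step 3: correlation of $S$ with the future.** Put $w_{y,j}(x)=\Pi_{y-1}[\omega(y)f_j(x)]$.

For $t<T_{y-1}$, the field $\omega_t-\omega$ is an integral of the directions $\mathrm{Cov}(\omega'(x),\omega(\cdot))$ over points $x<y-1$. Such a shift changes $\Pi_{y-1}\omega$ and leaves $\omega-\Pi_{y-1}\omega$ unchanged. The latter field is independent of $\mathcal A_y$. So on $\{t<T_{y-1}\}$,
$$
\mathbb E[\omega(y)f_j(Z_t)\mid\mathcal A_y]=w_{y,j}(Z_t).
$$
Together with (12), this gives
$$
\mathbb E\big[e^{-\varepsilon\zeta_k}G(\omega_{\zeta_k})S\big]=\int_5^{n-1}\mathbb E\int_0^\infty r_y(t)\,e^{-\varepsilon t}\,w_{y,j(t)}(Z_t)\,dt\,dy .
$$
Apply Cauchy–Schwarz with weight $r_y(t)$, and then Lemma 1(a) with $\kappa(u)=e^{-\theta u}(\theta u)^j/j!$. The square of the last expression is at most
$$
\frac n{\delta\theta}\sum_{j<l}\int_5^{n-1}\int_{I_y}\|w_{y,j}(x)\|^2\,dx\,dy . \tag{16}
$$

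Lemma 3 says that $w_{y,j}(y)=-\frac12\Pi_{y-1}f_j'(y)+o(1)$ as $\varepsilon\to0$. By (3), $\|w_{y,j}'\|\le C\|f_j'\|$. Hence, for $x\in I_y$,
$$
\|w_{y,j}(x)\|\le\tfrac12\|f_j'(y)\|+C\int_{y-4}^y\|f_j'\|+o(1).
$$
By (13), the quantity (16) is at most $Cn\delta^{-1}(\|f_l\|_V^2-\|f_0\|_V^2)+o(1)$.

Let $\varepsilon\to0$ and then $\theta\to\infty$. By strong continuity, $f_0\to P_hG$ and $f_l\to P_{h-s}G$ in $\|\cdot\|_V$, and $G(\omega_{\zeta_k})\to G_h$ in $L^2$. We conclude that
$$
\limsup_{\theta\to\infty}|\mathbb E[G_hS]|\le Cn\,\delta^{-1/2}\sqrt{v(h-s)-v(h)} . \tag{17}
$$

**Step 4: conclusion.** Since $s_l\to s$ in probability,
$$
\liminf_{\theta\to\infty}\mathbb P(T_n\le\zeta_l)\ge\mathbb P(A_{T_n}<s).
$$
Write $G_0=S+(G_0-S)$ and choose $\delta$ small in terms of $\gamma$. Then (14) and (17) give (11).

For (10), note that
$$
G_h-G_0=\int_0^{\tau_h}\big(b(X_t)-b(n-X_t)\big)\,dt .
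$$
Its $L^1$ norm is at most $Ch$ by Lemma 1(a), and its $L^4$ norm is at most $C\sqrt n$ by Lemma 1(b). By interpolation, its $L^2$ norm is at most $C\sqrt n\,(h/\sqrt n)^{1/3}$. Now write $\mathbb E[G_0S]=\mathbb E[G_hS]+\mathbb E[(G_0-G_h)S]$ and use (14), (15) and (17). ∎

## 6. The sharp moment bound

**Proposition 6.** *For $X_0=0$, $p\ge1$ and $t\ge1$, we have $\|X_t\|_{L^p}\le C_pt^{2/3}$.*

*Proof.* **Step 1: one crossing is slow.** For any integer $i\ge1$, some $h\in\{2s,\dots,(i+1)s\}$ satisfies $v(h-s)-v(h)\le C/i$. In (10), choose first $\gamma$ small, then $i$ large, then $s/\sqrt n$ small. This yields $c_1>0$ such that, for all large $N$ and all $m\ge1$,
$$
\mathbb P_V(T_N\le\tau_s)\le\tfrac18,\qquad s:=c_1\sqrt N .
$$

Take $m=\beta N$, where $\beta\in(0,\frac14)$ is a small constant. Let $\varrho=T_N\wedge\tau_s$, and let $O$ be the time spent in $[\beta N,2\beta N]$ before $\varrho$. By Lemma 1(c) with $\ell=m$, we can fix $\beta$ so that $\mathbb P_V(O\ge ms/2)\ge\frac34$ for large $N$. With $\lambda=4/(ms)\asymp N^{-3/2}$, it follows that
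$$
\mathbb E_Ve^{-\lambda O}\le\tfrac12 . \tag{18}
$$

**Step 2: iteration.** For $k\ge0$ let $U_k=\lambda1_{[\beta N,(3k+5)N]}$ and $D_k=[(3k+1)N,(3k+5)N]$. Define
$$
\Phi_k^\varepsilon=\int_0^\infty\lambda1_{D_k}(X_t)\exp\Big(-\varepsilon t-\int_0^tU_k(X_u)\,du\Big)dt\in[0,1],\qquad q_k=\mathbb E_V\Phi_k^0 .
$$
Let $\tilde\Phi_k^\varepsilon$ be the same functional with $U_k$ and $D_k$ translated by $3N$. Then
$$
\Phi_{k+1}^0\le e^{-\lambda O}\,\tilde\Phi_k^0 . \tag{19}
$$

Put $f(z)=\mathbb E_z\tilde\Phi_k^\varepsilon$. Apply the mirror version of Proposition 4 with origin $(3+\beta)N$, scale $4N$ and $d=\beta N$. Its hypotheses hold for large $N$, since $\lambda N\asymp N^{-1/2}$. For small $\varepsilon$, we obtain a function $g\ge0$ of $\omega|_{[3N,\infty)}$ such that
$$
\int_{-\infty}^{3N}\|f'\|^2+\sup_{-\beta N\le x\le3N}\|f(x)-g\|^2\le Ce^{-c\sqrt N}. \tag{20}
$$
The constants do not depend on $k$. Averaging over $x\in[3N-\beta N,3N]$ and using translation invariance, we find $\mathbb Eg\le q_k+Ce^{-c\sqrt N}$.

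By (5),
$$
\mathbb E_V[\tilde\Phi_k^\varepsilon\mid\mathcal F_\varrho]=f(Z_0)+\int_0^\varrho e^{-\varepsilon t}f'(Z_t)\,dB_t .
$$
By Lemma 1(a), the stochastic integral has second moment at most $s\int_{-\infty}^N\|f'\|^2$. So by (20), this conditional expectation is within $Ce^{-c\sqrt N}$ of $g(\omega)$ in $L^2$.

The variable $O$ is $\mathcal F_\varrho$-measurable. It is a function of $X_0$, $B$ and $\omega|_{(-\infty,N]}$, so it is independent of $g(\omega)$. Using (18) and (19) and letting $\varepsilon\to0$, we obtain
$$
q_{k+1}\le\tfrac12q_k+Ce^{-c\sqrt N},\qquad\text{hence}\qquad q_k\le2^{-k}+Ce^{-c\sqrt N}.
$$

**Step 3: moments.** Let $\mathbf e$ be an independent exponential time of rate $\lambda$. Since $U_k\le\lambda$, we have $\mathbb P_V(X_{\mathbf e}\in D_k)\le q_k$. For the polymer started at 0, it follows that
$$
\mathbb P\big(3k+2\le|X_{\mathbf e}|/N\le3k+5\big)\le2q_k .
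$$
Summing over $k\le N^2$ gives $\mathbb E[|X_{\mathbf e}|^p;\,|X_{\mathbf e}|\le N^3]\le C_pN^p$. By (2), the remaining part is at most $N^{-3p}\,\mathbb E|X_{\mathbf e}|^{2p}\le C_p$.

The function $M(t)=\|X_t\|_{L^p}$ is subadditive, because $X$ has stationary increments. So for $t=1/\lambda$,
$$
M(t)\le\frac2t\int_0^tM(u)\,du\le2\big(e\,\mathbb E|X_{\mathbf e}|^p\big)^{1/p}\le C_pt^{2/3}.
$$
Since $N$ is any large real number, this covers all large $t$. Bounded $t$ is covered by (2). ∎

## 7. Subsequential limits

**Lemma 7.** *The family $(X^N,H^N)_{N\ge1}$ is tight, and every limit point as $N\to\infty$ is admissible.*

*Proof.* Proposition 6 and (2) give $\|X^N_t-X^N_u\|_{L^p}\le C_p|t-u|^{1/2}$ for $|t-u|\le1$.

For each $t$, the profile $H^N_t(X^N_t+\cdot)-H^N_t(X^N_t)$ has the law of $H^N_0$. This is a Gaussian process with stationary increments of variance at most $C|x-x'|$. Its $\frac13$-Hölder seminorm on $[-r,r]$ is therefore at most $K(1+r)$ for all $r$, where $K$ is bounded in each $L^p$ uniformly in $N$. Using the moments of $X^N_t$, we get, for $t,x,x'$ in a bounded set,
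$$
\|H^N_t(x)-H^N_t(x')\|_{L^p}\le C_p|x-x'|^{1/3}.
$$
Also $\int|H^N_t-H^N_u|\,dx\le C|t-u|$. Averaging over an interval of length $|t-u|^{3/4}$ gives $\|H^N_t(x)-H^N_u(x)\|_{L^p}\le C_p|t-u|^{1/4}$. Kolmogorov's criterion gives tightness.

The function $H^N_t-H^N_0$ is the occupation measure of $X^N$ convolved with the approximate identity $\sigma^{-2}Nb(N\cdot)$. This gives property 1. Property 2 follows by computing covariances, property 3 from stationarity of $\eta$, and property 4 from Proposition 6. ∎

**Lemma 8.** *Let $(\mathsf X,\mathsf H)$ be admissible and write $\mathsf t_h=\mathsf t^0_h$.*

*(a) For each $y$, $\mathsf L_\infty(y)=\infty$ almost surely. For each $h\ge0$, $\Theta_{\mathsf t_h}$ has the law of $\Theta_0$, and $\mathsf t$ is almost surely continuous at $h$. Also $\mathsf t_0=0$ almost surely.*

*(b) The law of $(\mathsf X,\mathsf H)$ is determined by the joint law of the forward lines with rational indices.*

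*Proof.* Let $\kappa,g,\Psi\ge0$. Stationarity gives
$$
\mathbb E\int_0^T\kappa(\mathsf L_t(0))g(\mathsf X_t)\Psi(\Theta_t)\,dt=\mathbb E\Big[\Psi(\Theta_T)\int_0^T\kappa\big((\mathsf L_T-\mathsf L_u)(\mathsf X_u)\big)\,g(\mathsf X_T-\mathsf X_u)\,du\Big].
$$
By the occupation formula, the inner integral equals $\int g(\mathsf X_T-x)\int_0^{\mathsf L_T(x)}\kappa(h)\,dh\,dx$. Hence
$$
\mathbb E\int_0^\infty\kappa(\mathsf L_t(0))g(\mathsf X_t)\Psi(\Theta_t)\,dt\le\mathbb E\Psi(\Theta_0)\int_0^\infty\kappa\int_{\mathbb R} g . \tag{21}
$$

(a) As in Lemma 1(b), inequality (21) and property 4 give $\mathsf L_\infty(0)=\infty$.

Take $\kappa$ continuous with compact support, take $0\le\Psi\le1$ continuous, and let $g$ approximate $\delta_0$. By Fatou's lemma,
$$
\int\kappa(h)\,\mathbb E\Psi(\Theta_{\mathsf t_h})\,dh\le\mathbb E\Psi(\Theta_0)\int\kappa .
$$
Using also $1-\Psi$ and right-continuity, we see that $\Theta_{\mathsf t_h}$ has the law of $\Theta_0$ for every $h$.

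The local time at 0 of $\Theta_{\mathsf t_0}$ increases immediately, so $\mathsf t_0=0$ almost surely. The monotone process $\mathsf t$ has stationary increments, so it has no fixed discontinuity. Finally,
$$
\mathsf L_{\mathsf t_h}(y)-h=\big(\mathsf H_{\mathsf t_h}(y)-\mathsf H_{\mathsf t_h}(0)\big)-\mathsf H_0(y)
$$
is a difference of two centred Gaussian variables of variance $|y|$. Thus $\mathsf L_\infty(y)=\infty$ and $\mathbb E\mathsf L_{\mathsf t_h}(y)=h$.

(b) The last identity shows that (21) with $\kappa=1_{[0,1]}$ is an equality for $\Psi=1$. Applying (21) to $\Psi$ and $1-\Psi$, we get, for $0\le\Psi\le1$ and any $R$,
$$
\mathbb E\Psi(\Theta_0)=\mathbb E\int_0^{\mathsf t_1}1_{[R,R+1]}(\mathsf X_t)\,\Psi(\Theta_t)\,dt . \tag{22}
$$

Since $\Lambda_{0,0}=\mathsf H_0$ on $[0,\infty)$, the forward lines determine $\mathsf H_0$ there, and hence the $\phi_{z,y}(h)$. Let $t=\mathsf t^y_{h'}$ with rational $y,h'\ge0$. Then $\mathsf X_t=y$, and for rational $z\ge0$,
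$$
\mathsf L_t(z)=\begin{cases}\phi_{y,z}(h')&z\ge y,\\ \sup\{h\in\mathbb Q_+:\phi_{z,y}(h)\le h'\}&z<y,\end{cases}
$$
with $\sup\emptyset=0$. So the lines also determine $\int_0^\infty\mathsf L_t$, the time spent in $(0,\infty)$ up to $t$.

These times $t$ include $\mathsf t_1$ and are dense in $\{t:\mathsf X_t>0\}$. By continuity, the lines determine the path obtained from $\mathsf X|_{[0,\mathsf t_1]}$ by deleting the time spent in $(-\infty,0]$. They also determine the corresponding profiles on $[0,\infty)$.

Suppose $\Psi$ depends only on times in $[0,R]$ and positions in $[-R,R]$, and vanishes unless the path stays in $(-R,R)$ up to time $R$. Then the integral in (22) is a measurable function of the lines, and this function is the same for every admissible pair. As $R\to\infty$, such $\Psi$ determine the law. ∎

## 8. Identification of the limit

Let $(\mathsf X,\mathsf H)$ be a limit point. Limits in $N$ are taken along the corresponding subsequence. Let $\mathbb P_x$ be the law of the pair translated so that $\mathsf X_0=x$.

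### 8.1 Spatial independence

For a bounded open interval $I$, fix a continuous function $W_I\ge0$ that is positive exactly on $I$. Let $\mathcal D_I$ be generated by the increments of $\mathsf H_0$ on $I$ and by the path $\mathsf X$ time-changed by the inverse of $\int_0^tW_I(\mathsf X_u)\,du$. This clock tends to infinity by Lemma 8(a). The $\sigma$-field $\mathcal D_I$ increases with $I$, and it determines $\phi_{z,y}$ for $z,y\in I$.

**Lemma 9.** *If $\sup I<\inf I'$, then $\mathcal D_I$ and $\mathcal D_{I'}$ are independent under each $\mathbb P_x$. The restriction of $\mathbb P_x$ to $\mathcal D_{I'}$ is the same for all $x<\inf I'$.*

*Proof.* **Step 1: test functions.** Given the path, let $\zeta_1<\zeta_2<\cdots$ be Poisson points of intensity $\theta W_I(\mathsf X_t)\,dt$. For continuous $\psi_i$ with $|\psi_i|\le1$, put
$$
\Phi=\mathbb E\Big[\prod_{i=1}^k\psi_i(\mathsf X_{\zeta_i})\,\Big|\,\mathsf X\Big].
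$$
Let $\Gamma$ be a bounded continuous function of finitely many increments of $\mathsf H_0$ on $I$.

Let $\theta\to\infty$, with $\psi_i=1$ except at finitely many indices $i=\lceil\theta s\rceil$. This recovers products of functions of the time-changed path at any fixed times $s$ outside a countable set. It therefore suffices to test the lemma on products $\Gamma\Phi$ and their analogues $\Gamma'\Phi'$ for $I'$.

**Step 2: locality.** For the polymer, put
$$
V(x)=\sigma N^{-3/2}\theta W_I(x/N),\qquad f_k=1,\qquad f_{j-1}=K_V^\varepsilon\big(\psi_j(\cdot/N)f_j\big).
$$
Choose $\varepsilon=o(N^{-3/2})$ small enough for the finitely many uses of Proposition 4 below. We have $|f_j|\le1$ and $\int\|f_j'\|^2\le2\int V\asymp N^{-1/2}$.

Call a quantity *negligible* if it decays faster than every power of $N$. Let $q=\sup I$ and fix $d,R>0$, with $R$ large. We claim that
$$
\int_{(q+d)N}^\infty\|f_j'\|^2\quad\text{and}\quad\sup_{|x|\le RN}\|(1-\Pi_{(q+d)N})f_j(x)\|\quad\text{are negligible.} \tag{23}
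$$
We prove this by downward induction on $j$, with $d_j=d(k-j)/k$ in place of $d$. The case $j=k$ is trivial.

In the definition of $f_{j-1}$, split $f_j$ into $\Pi_{(q+d_j)N}f_j$ and a remainder. The remainder has negligible $\|\cdot\|_V$ norm, so its contribution is negligible by (6) and (7). To the main part apply Proposition 4 with origin $(q+d_j)N$, scale a large multiple of $N$, and distance $dN/k$. This proves (23).

The functions $g_j$ associated with $\Phi'$ satisfy the mirror statement. Take $3d<\inf I'-\sup I$.

**Step 3: factorization.** Start the polymer uniformly in $[Nx,Nx+1]$, so that the law of $Z_t$ is at most $\mu$ for all $t$. Let $\Phi_N$ be $\Phi$ evaluated on the rescaled polymer, with an extra factor $e^{-\varepsilon\zeta_k}$, where $\zeta_k$ is measured in unscaled time. By (5),
$$
M_t:=\mathbb E[\Phi_N\mid\mathcal F_t]=f_0(Z_0)+\sum_{j<k}\int_0^tp_j(u)f_j'(Z_u)\,dB_u .
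$$
Here $p_j(u)$ is the conditional expectation, given the path, of $e^{-\varepsilon u}1_{\{\zeta_j\le u<\zeta_{j+1}\}}\prod_{i\le j}\psi_i(X_{\zeta_i}/N)$, with $\zeta_0=0$. In particular $|p_j|\le1$. Define $M'$ from $\Phi'$ in the same way.

At $t=TN^{3/2}/\sigma$, the covariation satisfies
$$
\mathbb E|\langle M,M'\rangle_t|\le t\sum_{i,j}\int\|f_i'\|\,\|g_j'\| .
$$
This is negligible by (23) and its mirror image. Also $f_0$ and $g_0$ vary by $o(1)$ in $L^2(\pi)$ over $[Nx,Nx+1]$. Hence, with $\Gamma,\Gamma'$ evaluated on $H^N_0$,
$$
\begin{aligned}
\mathbb E[\Gamma\Gamma'M_tM_t']&=\mathbb E[\Gamma f_0(Nx)\,\Gamma'g_0(Nx)]+o(1)\\
&=\mathbb E[\Gamma f_0(Nx)]\;\mathbb E[\Gamma'g_0(Nx)]+o(1).
\end{aligned}
$$
The second equality uses (23) and the finite range of dependence of $\pi$.

Let $N\to\infty$ and then $T\to\infty$. The limiting clocks tend to infinity, so the probability that some required Poisson point occurs after $t$ tends to 0. Thus $M_t-\Phi_N$ and $M'_t-\Phi'_N$ tend to 0 in $L^2$, and we obtain
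$$
\mathbb E_x[\Gamma\Phi\,\Gamma'\Phi']=\mathbb E_x[\Gamma\Phi]\,\mathbb E_x[\Gamma'\Phi'].
$$

Finally, if $x,x'<\inf I'$, the mirror image of (23) with small $d$ gives $\|g_0(Nx)-g_0(Nx')\|\to0$. This proves the second assertion. ∎

### 8.2 The forward lines are Brownian in a common filtration

From now on we work under $\mathbb P_0$. For $y\ge0$ let
$$
\mathcal G_y=\sigma(\mathcal D_I:\sup I<y),\qquad \mathcal R_y=\sigma(\mathcal D_I:\inf I>y).
$$
By continuity, the forward lines are adapted to $(\mathcal G_y)$. Joint continuity of $\mathsf L$ gives, for $y'>y$,
$$
\phi_{y,y'}(h)=\inf_{h'>h}\limsup_{\delta\downarrow0}\phi_{y+\delta,y'}(h'),
$$
so $\phi_{y,y'}$ is $\mathcal R_y$-measurable.

By Lemma 9, $\mathcal R_y$ is independent of $\mathcal G_y$, and $\mathbb P_0=\mathbb P_y$ on $\mathcal R_y$. Hence
$$
\big(\mathsf H_0(y+\cdot)-\mathsf H_0(y),\ \phi_{y,y+\cdot}\big)\ \text{ is independent of }\mathcal G_y\text{ and has the law of }\big(\mathsf H_0,\phi_{0,\cdot}\big), \tag{24}
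$$
as processes on $[0,\infty)$.

Let $0\le z\le y\le y'$ and $h'=\phi_{z,y}(h)$. Monotonicity of local time gives
$$
\phi_{y,y'}(h'-)\le\phi_{z,y'}(h)\le\phi_{y,y'}(h'),
$$
where $\phi_{y,y'}(0-)=0$. The level $h'$ is $\mathcal G_y$-measurable. By (24) and Lemma 8(a), the two outer terms agree almost surely. Thus
$$
\Lambda_{z,h}(y')=\Lambda_{y,h'}(y')\quad\text{a.s.} \tag{25}
$$

By (24), (25) and Lemma 8(a), each forward line is a $(\mathcal G_y)$-Brownian motion. The same facts show that any two lines $\Lambda,\Lambda'$ started at or before $y$ satisfy
$$
\mathbb E\big[(\Lambda(y+r)-\Lambda(y))(\Lambda'(y+r)-\Lambda'(y))\mid\mathcal G_y\big]=r\,\rho_r\big(|\Lambda(y)-\Lambda'(y)|\big), \tag{26}
$$
where
$$
\rho_r(h)=r^{-1}\,\mathbb E\big[(\mathsf H_{\mathsf t_h}(r)-h)\,\mathsf H_0(r)\big]\in[-1,1].
$$

### 8.3 Distinct lines are orthogonal

**Lemma 10.** *As $r\to0$, $\rho_r\to0$ in Lebesgue measure on $(0,\infty)$. There is $c_0>0$ such that $\limsup_{r\to0}\rho_r(h)\le1-c_0$ for every $h>0$.*

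*Proof.* Use the notation of §5 with $n=rN$ and $m=\sqrt N$. Let $\rho^N(h)$ be the correlation of $G_h$ and $G_0$. We first check that
$$
\rho^N(h\sqrt N/\sigma)\to\rho_r(h). \tag{27}
$$
We have $\int V(H_t-H_0)=\int_0^t(b*V)(X_u)\,du$. By Lemma 1(a), its maximal difference from $\sigma^2A_t$ over $t\le\tau_s$ has mean at most $Cs/m$. So the clock $\sigma A/\sqrt N$, in rescaled time, converges locally uniformly to $\mathsf L_\cdot(0)$, jointly with the pair. By Lemma 8(a), its inverse at $h$ converges to $\mathsf t_h$. The variables $G_h/\sqrt N$ are Gaussian with bounded variance, so uniform integrability gives (27).

Fix $\gamma>0$. By Lemma 1(c),
$$
\mathbb P_V(A_{T_n}\ge s)\le\mathbb P_V(T_n>\tau_{s/2})\le C(\sqrt n/s+1/m).
$$
Take $s=K_\gamma\sqrt n$ with $K_\gamma$ large. Since $\mathbb EG_0^2\sim\sigma^2n$, inequality (11) gives, for large $N$ and all $h>s$,
$$
|\rho^N(h)|\le\gamma+C_\gamma\sqrt{v(h-s)-v(h)} .
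$$
The last term can be bounded in two ways. First,
$$
\int_s^\infty\big(v(h-s)-v(h)\big)\,dh\le Cs .
$$
Second,
$$
v(h-s)-v(h)\le v(0)-v(h)=\tfrac1n\mathbb E_V\mathrm{Var}(G_h\mid Z_0)\le\tfrac1n\mathbb E_V(G_h-G_0)^2\le C\big(1-\rho^N(h)\big).
$$
By (27) and Fatou's lemma, with $C_\gamma$ independent of $r$,
$$
\int_0^\infty(|\rho_r(h)|-\gamma)_+^2\,dh\le C_\gamma\sqrt r,
$$
$$
|\rho_r(h)|\le\gamma+C_\gamma\sqrt{1-\rho_r(h)}\qquad(h>C_\gamma\sqrt r).
$$
The first inequality gives convergence in measure. The second, with $\gamma=\frac12$, keeps $\rho_r(h)$ uniformly away from 1. ∎

**Proposition 11.** *The forward lines of $(\mathsf X,\mathsf H)$ are coalescing Brownian motions.*

*Proof.* Take two lines, let $y_0$ be the larger of their starting points, and put $D=\Lambda-\Lambda'$. By the Kunita–Watanabe inequality, $d\langle\Lambda,\Lambda'\rangle_y=\chi_y\,dy$ for a predictable process $\chi$ with $|\chi|\le1$. By (26) and Lebesgue's differentiation theorem,
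$$
\rho_r(|D_y|)=\mathbb E\Big[\frac1r\int_y^{y+r}\chi_u\,du\,\Big|\,\mathcal G_y\Big]\longrightarrow\chi_y\qquad(r\to0) \tag{28}
$$
in $L^1(dy\otimes\mathbb P_0)$ on any bounded interval $[y_0,y_1]$.

The second assertion of Lemma 10 gives $\chi\le1-c_0$ almost everywhere on $\{D\ne0\}$. On this set, $d\langle D\rangle_y\ge2c_0\,dy$. By the occupation times formula for the martingale $D$, the finite measure
$$
E\mapsto\mathbb E\int_{y_0}^{y_1}1\{D_y\ne0,\ |D_y|\in E\}\,dy
$$
is therefore absolutely continuous. The first assertion of Lemma 10 and (28) now give $\chi=0$ almost everywhere on $\{D\ne0\}$.

If $D_{y_0}=0$, then $D$ stays zero by (25). Otherwise $D$ cannot change sign, because the two lines are profiles at two times and $\mathsf H_t$ is nondecreasing in $t$. Then $|D|$ is a nonnegative martingale, so it stays at zero once it gets there.

The lines are thus Brownian motions in a common filtration, orthogonal until they meet and equal afterwards. Lévy's characterization, applied between successive starting and meeting times, identifies any finite family of them as coalescing Brownian motions. ∎

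### 8.4 Proofs of the theorems

*Proof of Theorem 1.* Let $\omega\sim\pi$. By Lemma 7, the family $(X^N,H^N)$ is tight and its limit points are admissible. By Proposition 11 and (T), their forward lines have the same law as those of $(\mathfrak X,\mathfrak H)$. By Lemma 8(b), every limit point has the law of $(\mathfrak X,\mathfrak H)$.

Now let $g$ be a probability density with respect to $\pi$. Let $\Psi_N=\Psi(X^N,H^N)$, with $\Psi$ bounded and uniformly continuous. By tightness, restarting the polymer at a fixed unscaled time $t$ changes $\Psi_N$ by $o(1)$ in probability. Stationarity then gives, for each $T$,
$$
\mathbb E[g(\eta_0)\Psi_N]=\mathbb E\Big[\Psi_N\,\frac1T\int_0^Tg(\eta_t)\,dt\Big]+o(1).
$$
By ergodicity, the time average tends to 1 in $L^1$ as $T\to\infty$. So the limit under the initial law $g\,d\pi$ is the same. ∎

*Proof of Theorem 2.* With $N=(\sigma t)^{2/3}$ we have $X_t/(\sigma t)^{2/3}=X^N_1$, which converges in law to $\mathfrak X_1$. By Proposition 6, all powers of $|X^N_1|$ are uniformly integrable. The limiting moments are positive because $\mathfrak X_1$ has a density [4]. ∎

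## References

1. D. Amit, G. Parisi, L. Peliti, Asymptotic behavior of the "true" self-avoiding walk, *Phys. Rev. B* 27 (1983), 1635–1645.
2. G. Cannizzaro, H. Giles, An invariance principle for the 2d weakly self-repelling Brownian polymer, *Probab. Theory Related Fields* (2025); arXiv:2403.06730.
3. L. Dumaz, Large deviations and path properties of the true self-repelling motion, arXiv:1105.2948.
4. L. Dumaz, B. Tóth, Marginal densities of the "true" self-repelling motion, *Stochastic Process. Appl.* 123 (2013), 1454–1471.
5. R. Durrett, L. C. G. Rogers, Asymptotic behavior of Brownian polymers, *Probab. Theory Related Fields* 92 (1992), 337–349.
6. H. Giles, L. Gräfner, Construction of the 1d self-repelling Brownian polymer, arXiv:2509.05286.
7. I. Horváth, B. Tóth, B. Vető, Diffusive limits for "true" (or myopic) self-avoiding random walks and self-repellent Brownian polymers in $d\ge3$, *Probab. Theory Related Fields* 153 (2012), 691–726.
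8. S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.
9. T. Komorowski, C. Landim, S. Olla, *Fluctuations in Markov Processes*, Springer, 2012.
10. E. Kosygina, L. Marêché, T. Mountford, J. Peterson, Functional limit theorems for self-interacting random walks, arXiv:2610.28935.
11. E. Kosygina, J. Peterson, Convergence of rescaled "true" self-avoiding walks to the Tóth–Werner "true" self-repelling motion, arXiv:2502.10960.
12. T. Mountford, P. Tarrès, An asymptotic result for Brownian polymers, *Ann. Inst. H. Poincaré Probab. Statist.* 44 (2008), 29–46.
13. C. M. Newman, K. Ravishankar, Convergence of the Tóth lattice filling curve to the Tóth–Werner plane filling curve, *ALEA* 1 (2006).
14. P. Tarrès, B. Tóth, B. Valkó, Diffusivity bounds for 1D Brownian polymers, *Ann. Probab.* 40 (2012), 695–713.
15. B. Tóth, The "true" self-avoiding walk with bond repulsion on $\mathbb Z$: limit theorems, *Ann. Probab.* 23 (1995).
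16. B. Tóth, W. Werner, The true self-repelling motion, *Probab. Theory Related Fields* 111 (1998), 375–452.
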